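\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{{\bf Proof. }}{\hfill$\square$ \vskip .5cm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cE}{{\cal E}}
\newcommand{\eps}{{\epsilon}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The region accessible to a vacancy in a domino tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the size distribution of the region which a single vacancy can visit, by sliding dominos, in a random domino tiling of a large square. In the limit of an infinite board this region is almost surely finite, and the probability that it consists of exactly $s$ positions is
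$$(c_1+o(1))\,s^{-9/8}$$
for a constant $c_1>0$. This proves the law predicted by Bouttier, Bowick, Guitter and Jeng.

The same method shows that in the two-dimensional abelian sandpile the expected number of waves of size $s$ is asymptotic to a constant times $1/s$.
\end{abstract}

\begin{center}
{\bf R\'esum\'e}\end{center}
{\small Dans un pavage al\'eatoire du plan par dominos comportant une seule lacune, la probabilit\'e que celle-ci puisse atteindre exactement $s$ positions est \'equivalente \`a $c_1s^{-9/8}$. La m\^eme m\'ethode donne la loi en $1/s$ pour la taille des ondes du tas de sable ab\'elien.}

\section{Introduction}
Leave the central square of an odd-sided board empty and cover the other squares with dominos. A domino which points at the empty square can slide into it, and the vacancy then reappears two squares away. How much of the board can the vacancy explore?

Bouttier, Bowick, Guitter and Jeng \cite{BBGJ} studied this question as a model of transport in a close-packed medium. From numerical evaluation of determinants and a scaling argument they concluded that the vacancy is trapped, but only weakly: the size of its trap should have a power law with exponent $9/8$. Poghosyan, Priezzhev and Ruelle \cite{PPR} computed exact jamming probabilities, confirming in particular the value $57/4-10\sqrt2$ for the probability that the vacancy cannot move at all. To our knowledge the power law has not been proved, even for the tail of the distribution. We prove it pointwise and with a sharp constant.

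\begin{thm}\label{main}
Let $P_L$ be the uniform measure on domino tilings of the $(4L+1)\times(4L+1)$ board with its central square removed, and let $A$ be the set of positions which the vacancy can reach. The limits $p(s)=\lim_{L\to\infty}P_L(|A|=s)$ exist and sum to $1$. There is a constant $c_1\in(0,\infty)$ such that
$$p(s)=(c_1+o(1))\,s^{-9/8}\qquad\mbox{as }s\to\infty.$$
\end{thm}

\begin{cor}
On the infinite board, the probability that the vacancy can reach at least $s$ positions is $(8c_1+o(1))s^{-1/8}$. The $q$-th moment of the number of positions is finite if and only if $q<1/8$.
\end{cor}

The constant has the form
\begin{equation}\label{c1}
c_1=c_0\int\beta^{-1/4}\,\kappa(d\beta),\qquad c_0=2^{5/8}\,{\sf G}(3/2)^{-2}=1.349\ldots,
\end{equation}
where ${\sf G}$ is the Barnes function. The finite measure $\kappa$ describes the ratio of the logarithmic capacity to the square root of the area for a large piece cut off from the uniform spanning tree (see Lemma \ref{local}).
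\medskip

\noindent{\bf Remarks}

\noindent{\bf 1.} The main idea comes from Kenyon's paper \cite{Kenyon}. There a hole in a tiled region is treated as the branch point of a double cover, and ratios of determinants are found by cutting a slit one step at a time. Each step gives a lattice factor and a correction of order $1/j$, and the corrections add up to a critical exponent. Kenyon's application to loop-erased random walk needs the black hole to lie on the boundary. Our vacancy is a black hole in the interior, and the cycles which can then surround it form the walls of the trap.
\smallskip

\noindent{\bf 2.} In \cite{BBGJ} it is also predicted that the vacancy reaches the boundary with probability of order $L^{-1/4}$. This probability equals $e^{-2m^{\rm odd}(D)}$ in the notation of section \ref{cover}. Its asymptotics are therefore contained in the work of Lawler \cite{Law} and Bene\v s, Lawler and Viklund \cite{BLV} on loops of odd winding, and we claim nothing new about it.
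\smallskip

\noindent{\bf 3.} Pieces cut off from a spanning tree have been studied by Kassel, Kenyon and Wu \cite{KKW}, who computed moments of their area, and by Benoist and Dub\'edat \cite{BD}, who used their boundaries to construct an SLE$_2$ loop measure. These results do not concern the probability of one exact area. For exact sizes, Cannon, Pegden and Tucker-Foltz \cite{CPT} proved polynomial lower bounds on grids.
\smallskip

\noindent{\bf 4.} We do not treat the speed of a randomly moving vacancy, which is also discussed in \cite{BBGJ}.
\bigskip

The scaling argument behind the exponent is short. The vacancy should travel a distance $r$ with probability $r^{-1/4}$, and a trap of diameter $r$ should have area $r^2$. So the tail is $s^{-1/8}$, and one differentiates.

Two things are missing from this argument. One is the effect of the shape of the trap, whose boundary is a random fractal. We show that the shape enters only through its capacity. The other is the right to differentiate, which amounts to a local limit theorem for the area. This second step also applies to the abelian sandpile. Priezzhev, Ktitarev and Ivashkevich \cite{PKI} argued that the waves of topplings making up an avalanche have size distribution $1/s$. Inequalities for avalanche exponents were derived from waves in \cite{BHJ}, and avalanches in $\Z^2$ were recently shown to be finite \cite{BR}. We obtain the exact law for waves.

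\begin{thm}\label{waves}
Add a grain at the origin to a uniform recurrent sandpile on $[-N,N]^2\cap\Z^2$. The expected number of waves which topple exactly $s$ sites has a limit $w(s)$ as $N\to\infty$, and $s\,w(s)$ tends to a constant in $(0,\infty)$ as $s\to\infty$.
\end{thm}

The paper runs as follows. Section \ref{defs} collects definitions and the results we quote. Section \ref{cutting} writes the law of the trap as a spanning tree measure times a weight, states one lemma for each factor, and deduces Theorem \ref{main}. The lemmas are proved in sections \ref{weight} and \ref{area}. Section \ref{slits} computes the weight of a straight slit, and section \ref{sand} proves Theorem \ref{waves}.

\section{Definitions and Background}\label{defs}
\subsection{Boards with a vacancy}\label{boards}
Let $H$ be the subgraph of $\Z^2$ induced on $[-L,L]^2$. Let $D$ be the set of its bounded faces, regarded as points of the {\bf dual lattice} $\Z^2+(\frac12,\frac12)$. The squares of the board correspond to the vertices, edges and bounded faces of $H$, and the vacancy is the vertex $0$.

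Each domino joins an edge to a vertex or to a face. Following Temperley, draw it as an arrow which leaves that vertex or face along the edge or along its dual. A slide reverses an arrow pointing at the vacancy and moves the vacancy to its tail. Hence $A$ is the vertex set of the tree of arrows leading to $0$.

By Euler's formula a cycle of arrows encloses an odd number of squares, so it must surround $0$. Conversely, take one arrow from each point of $D$, and suppose that these form $j$ cycles, all surrounding $0$. By planar duality the edges of $H$ which they do not cross form a tree containing $0$, and $j$ other components with one cycle each. To complete the tiling we need only orient these $j$ cycles, so there are $2^j$ completions. If $j=0$ then $A$ is all of $H$. Otherwise $A$ is the set of vertices inside the innermost dual cycle. This is the ``spanning web'' description of \cite{BBGJ}.

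Let $\cA$ be the family of finite nonempty $A\subset\Z^2$ such that $A$ and its complement are both connected. These are the interiors of the simple dual cycles. Let $K(A)$ be the set of faces with at least one corner in $A$, and let $\tau(A)$ be the number of spanning trees of the graph induced on $A$.

\subsection{The double cover}\label{cover}
Let $\Delta$ be the Laplacian of the dual lattice, with diagonal entries $4$. Put signs on the dual edges so that their product along a cycle is $-1$ exactly when the cycle surrounds $0$, and let $\Delta^-$ be the Laplacian with these signs. It is the Laplacian acting on odd functions on the double cover branched at $0$. For finite $D$, the principal submatrices $\Delta_D$ and $\Delta_D^-$ are positive definite. Call their inverses $G_D$ and $G_D^-$.

By Forman's theorem \cite{Forman}, $\det\Delta_D^-$ counts the choices of one arrow from each point of $D$, with weight $2$ for each cycle surrounding $0$ and weight $0$ for any other cycle. In particular it is the number of tilings of our board. The determinant $\det\Delta_D$ counts the choices with no cycles.

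Let $m$ be the random walk loop measure \cite[Chapter 9]{LL}, and let $m^{\rm odd}(D)$ be the mass of the loops in $D$ which wind an odd number of times around $0$. Expanding both logarithms in closed walks gives
\begin{equation}\label{odd}
\det\Delta_D^-=e^{2m^{\rm odd}(D)}\det\Delta_D .
\end{equation}
On loops of diameter at least $\eps$ in a bounded disk, the rescaled measure $m$ converges weakly to the Brownian loop measure \cite{LTF}. The latter is finite on such loops and is conformally invariant \cite{LW}.

\subsection{Spanning trees}\label{trees}
Let $T$ be the uniform spanning tree of $\Z^2$. It has one end, and it is the limit of both free and wired trees in boxes \cite{Pem}. For $A\in\cA$ and an edge $e$ leaving $A$, let $\mu(A)$ be the probability that $e\in T$ and that $A$ is a component of $T-e$. This is a local event, and its probability does not depend on $e$. We regard $\mu$ as a measure on $\{A\in\cA:0\in A\}$.

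There is a finite version. Wire the outside of $[-N,N]^2$ to a sink, and consider spanning forests with two trees, rooted at $0$ and at the sink. Let $\mu_N$ give each forest mass $1/\tau_N$, where $\tau_N$ is the number of spanning trees of the wired box. Write $A$ for the vertex set of the tree of $0$. Then
$$\mu_N(A=A_0)\to\mu(A_0),\qquad \mu_N(z\in A)=g_N(0,z),$$
where $g_N$ is the Green's function of the box. The total mass is $g_N(0,0)=O(\log N)$. After normalization, $\mu_N$ is sampled by Wilson's algorithm \cite{Wilson} with these two roots.

We use the scaling limit of $T$, due to Barlow, Croydon and Kumagai \cite{BCK} and Holden and Sun \cite{HS}, and based on \cite{LSW}. Equip $T$ with $n^{-5/4}$ times its graph distance, $n^{-2}$ times counting measure, the map $z\mapsto z/n$ and the root $0$. As $n\to\infty$ it converges in law, in the spatial Gromov--Hausdorff--Prokhorov topology, to a complete, locally compact real tree $\cT$ with one end. The limit carries a root, a locally finite measure of infinite mass, and a continuous map $\phi:\cT\to\R^2$. Thus in a suitable coupling, for almost every radius, the balls about the roots embed isometrically in a common space in which the sets, roots and measures converge, and in which $v_n\to v$ implies $v_n/n\to\phi(v)$.

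\subsection{Capacity and random walk}
For a finite set $S$ in either lattice, let $\capa S$ be the logarithmic capacity of the union of the closed unit squares centered at its points. A set in the dual lattice is called {\bf connected} if this union is connected. Capacity is monotone, and on continua it is continuous in the Hausdorff metric. For a continuum it lies between $\diam/4$ and $\diam$, and it is at least $({\rm area}/\pi)^{1/2}$.

We use the Harnack and gradient inequalities for discrete harmonic functions, and the following standard estimates \cite{LL}. Suppose that a simple random walk starts within distance $t$ of a connected set of diameter at least $d$. If $d\ge\theta t$, it hits the set before moving $3t$ with probability at least $c(\theta)>0$. If $d\geq t$, it moves a distance $N\ge2d$ without hitting the set with probability at most
\begin{equation}\label{beurling}
C\,(t/d)^{1/2}/\log(N/d)
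\end{equation}
(the Beurling estimate). If $\theta t\le d<t$ and $N\ge 2t$, that probability is at most $C(\theta)/\log(N/t)$.

\section{Cutting out the accessible region}\label{cutting}
Let $K\subset D$ be a connected set containing the face $x_0=(\frac12,\frac12)$. Let $C_D(K)={\bf 1}^t(G_D|_K)^{-1}{\bf 1}$ be the effective conductance between $K$ and the outside of $D$. Define
$$W_D(K)=\frac{4\det(G_D^-|_K)}{C_D(K)\det(G_D|_K)}.$$

\begin{prop}\label{formula}
As $L\to\infty$, $W_D(K)$ has a limit $W(K)\in(0,\infty)$. For $0\in A_0\in\cA$, the probability $P_L(A=A_0)$ is nondecreasing in $L$ once $K(A_0)\subset D$, and its limit is $\mu(A_0)W(K(A_0))$.
\end{prop}

\begin{proof}
Put $K=K(A_0)\subset D$. We count the dual arrows whose innermost cycle is the boundary of $A_0$. There are $\tau(A_0)$ choices inside the cycle. The cycle has two orientations, each of weight $2$. The choices outside have total weight $\det\Delta^-_{D\setminus K}$. By Jacobi's identity,
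\begin{equation}\label{PL}
P_L(A=A_0)=4\tau(A_0)\det(G_D^-|_K).
\end{equation}
Since $\Delta^-$ is positive, $G_D^-|_K$ increases with $D$ as a quadratic form. Its eigenvalues are at least $1/8$ and (\ref{PL}) is at most $1$, so it converges. The same follows for any subset of $K$, and hence for every finite set.

The dual of $H\setminus A_0$ is the dual of $H$ with $K$ contracted to a point. Therefore $\tau(H\setminus A_0)=C_D(K)\det\Delta_{D\setminus K}$, and
$$\frac{\tau(A_0)\tau(H\setminus A_0)}{\tau(H)}=\tau(A_0)\,C_D(K)\det(G_D|_K).$$
The left side tends to $\mu(A_0)$, and the ratio of (\ref{PL}) to the right side is $W_D(K)$.

Finally, for any $K$, list its points in some order and take a Gaussian vector with covariance $G_D|_K$. The denominator of $W_D(K)$ is the determinant of the covariance matrix of the successive differences. This matrix converges to the corresponding positive definite matrix for the potential kernel.
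\end{proof}

The two factors in the limit are handled separately.

\begin{lemma}\label{Wlemma}
Uniformly over connected sets $K\ni x_0$, as $\diam K\to\infty$,
$$W(K)=(c_0+o(1))(\capa K)^{-1/4},$$
with $c_0$ as in (\ref{c1}).
\end{lemma}

\begin{lemma}\label{local}
There is a finite nonzero measure $\kappa$ on $[\pi^{-1/2},\infty)$ such that, for every bounded continuous function $F$,
$$\lim_{s\to\infty}\ s\sum_{A\ni0,\ |A|=s}\mu(A)\,F\!\left(\frac{\capa A}{\sqrt s}\right)=\int F\,d\kappa .$$
\end{lemma}

\noindent{\bf Proof of Theorem \ref{main}.}
Only finitely many sets $A\ni0$ in $\cA$ have size $s$. So by Proposition \ref{formula},
$$p(s)=\sum_{A\ni0,\ |A|=s}\mu(A)W(K(A)).$$
The diameter of $A$ tends to infinity with $s$, and $\capa K(A)/\capa A\to1$ uniformly. By Lemma \ref{Wlemma},
$$p(s)=(c_0+o(1))\,s^{-1/8}\sum_{A\ni0,\ |A|=s}\mu(A)\left(\frac{\capa A}{\sqrt s}\right)^{-1/4}.$$
The function $\beta^{-1/4}$ is bounded on $[\pi^{-1/2},\infty)$, so Lemma \ref{local} gives the asymptotics, with the constant (\ref{c1}).

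By (\ref{odd}), the probabilities (\ref{PL}) sum to $1-e^{-2m^{\rm odd}(D)}$. The total mass of odd loops in the plane is infinite, by (\ref{ratio}) below and Lemma \ref{Wlemma}. Monotone convergence now gives $\sum_s p(s)=1$.
\hfill$\square$

\section{The weight of a large cut}\label{weight}
We prove Lemma \ref{Wlemma}. For connected sets $x_0\in K\subset K'$, let $M(K,K')$ be the $m$-mass of the odd loops which avoid $K$ and meet $K'$. By Jacobi's identity and (\ref{odd}),
$$W_D(K)=\frac4{C_D(K)}\exp\Bigl(2m^{\rm odd}(D\setminus K)-2m^{\rm odd}(D)\Bigr).$$
Both $C_D(K)$ and $C_D(K')$ are asymptotic to $2\pi/\log L$. Hence
\begin{equation}\label{ratio}
W(K)/W(K')=e^{2M(K,K')}.
\end{equation}

\subsection{Passage to Brownian loops}
For continua $0\in{\bf K}\subset{\bf K}'$, define ${\bf M}({\bf K},{\bf K}')$ in the same way with Brownian loops. Let ${\bf B}_t$ be the closed disk of radius $t$ about $0$.

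Suppose that $d_n\to\infty$ and that $K_n/d_n$ converges to a continuum ${\bf K}\subset{\bf B}_1$ which is not a point. Let $K_n'$ be the set of dual points within distance $2d_n$ of $0$. We claim that
\begin{equation}\label{Mconv}
M(K_n,K_n')\to{\bf M}({\bf K},{\bf B}_2)<\infty .
\end{equation}

A loop counted on the left surrounds $K_n$, so it is macroscopic. Consider first the loops which stay within distance $td_n$ of $0$. A Brownian loop which avoids ${\bf K}$ is at positive distance from it. Nearby loops then avoid $K_n/d_n$ and have the same winding number. Almost every Brownian loop which meets ${\bf K}$ goes on to make arbitrarily small self-crossing circuits around its first point of contact. Nearby loops then meet $K_n/d_n$. The same applies to the disk. So for these loops (\ref{Mconv}) follows from the weak convergence quoted in section \ref{cover}.

Next consider the loops which meet $K_n'$, avoid $K_n$ and reach distance $td_n$, for large $t$. Decomposing them into round trips bounds their mass by $\sum_{j\ge1}{\rm tr}(\Pi^j)/j$. Here $\Pi(z,z')$, for $z,z'\in K_n'$, is the probability that a walk from $z$ reaches distance $td_n$ and then first re-enters $K_n'$ at $z'$, all without hitting $K_n$. The outward trip has probability $O(1/\log t)$. By Harnack's inequality, the law of the re-entry point is at most a constant times a fixed probability measure. Thus ${\rm tr}(\Pi^j)\le(C/\log t)^j$, and these loops have mass $O(1/\log t)$ uniformly in large $n$. The same bound passes to the limit, and (\ref{Mconv}) follows.

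\subsection{Conformal invariance}
For nested continua we have ${\bf M}({\bf K},{\bf K}'')={\bf M}({\bf K},{\bf K}')+{\bf M}({\bf K}',{\bf K}'')$. By scale invariance, then, ${\bf M}({\bf B}_1,{\bf B}_t)=\alpha\log t$ for a finite constant $\alpha$.

Odd loops which avoid ${\bf K}$ lie in the unbounded component of its complement. Map this component conformally onto the exterior of ${\bf B}_1$, by a map of the form $z/\capa{\bf K}+O(1)$ at infinity. The circle of radius $t$ goes to a curve lying between the circles of radii $t/\capa{\bf K}\pm O(1)$. So
$${\bf M}({\bf K},{\bf B}_t)=\alpha\log(t/\capa{\bf K})+o(1)\qquad\mbox{as }t\to\infty.$$
Subtracting ${\bf M}({\bf B}_2,{\bf B}_t)$ gives ${\bf M}({\bf K},{\bf B}_2)=\alpha\log(2/\capa{\bf K})$.

Together with (\ref{ratio}) and (\ref{Mconv}), this shows that $W(K_n)(\capa K_n)^{2\alpha}$ is asymptotic to a quantity which depends only on $d_n$. Apply this to two diagonal slits, of lengths about $d_n$ and $d_n/2$. Proposition \ref{slit} below shows that $2\alpha=1/4$ and that the quantity tends to $c_0$. Any sequence of sets with diameters tending to infinity has a subsequence of the kind considered, so the convergence is uniform.
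\hfill$\square$

\section{The area of the region}\label{area}
We prove Lemma \ref{local}. First we show that the law of the area converges on the scale of the area itself. Then we show that it is smooth on every smaller scale.

\subsection{The scaling limit of $\mu$}
Let $\nu_n$ be the image of $\mu$ under the map $A\mapsto(a,b)=(|A|/n^2,\capa A/n)$.

\begin{lemma}\label{scaling}
As $n\to\infty$, $\nu_n$ converges vaguely on $(0,\infty)^2$. In the coordinates $a$ and $\beta=b/\sqrt a$ the limit is $a^{-1}da\,\kappa(d\beta)$, where $\kappa$ is a locally finite measure on $[\pi^{-1/2},\infty)$.
\end{lemma}

\begin{proof}
Let $\eta_0=0,\eta_1,\dots$ be the path from $0$ to infinity in $T$. Let $A_k$ be the finite component of $T-\eta_k\eta_{k+1}$. These sets increase with $k$. Let $k(a,b)$ be the first $k$ for which $|A_k|\ge an^2$ or $\capa A_k\ge bn$.

Fix $A\ni0$ and an edge $uv$ with $u\in A$, $v\notin A$. The probability that $(A_k,\eta_k,\eta_{k+1})=(A,u,v)$ for some $k$ is $\mu(A)$. The sum of $|v|^2-|u|^2$ over all such edges is $4|A|$. Summing the increments of $|\eta_k|^2$ therefore gives
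\begin{equation}\label{flux}
\E|\eta_{k(a,b)}|^2=4\sum_{A\ni0}\mu(A)\,|A|\;1\{|A|<an^2,\ \capa A<bn\}.
\end{equation}

Use the coupling of section \ref{trees}. Let $\zeta(u)$, $u\ge0$, be the ray from the root of $\cT$. Let $\cT_u$ be the set of points whose ray to infinity contains $\zeta(u)$. It is compact, since $\cT$ has one end. The geodesic from the root to any sufficiently distant point therefore passes through $\zeta(u)$. It follows that $\eta_{\lfloor un^{5/4}\rfloor}\to\zeta(u)$ locally uniformly in $u$.

The point at which a branch joins a geodesic is a continuous function of three distances. So for $u'<u<u''$, the sets $A_{\lfloor un^{5/4}\rfloor}$ eventually contain all points converging to $\cT_{u'}$, and have all their limit points in $\cT_{u''}$. (Being connected, they cannot leave a ball whose interior contains $\cT_{u''}$.) Hence their rescaled areas and capacities converge to the measure of $\cT_u$ and to $\capa\phi(\cT_u)$, at the continuity points of these nondecreasing functions of $u$.

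A monotone function has only countably many levels of constancy. So for almost every $(a,b)$, almost surely $k(a,b)/n^{5/4}$ converges, and with it $\eta_{k(a,b)}/n$. As $|\eta_{k(a,b)}|\le4bn+1$, the left side of (\ref{flux}) divided by $n^2$ converges. Thus the distribution function of the measure $a\,\nu_n$ converges almost everywhere, which proves vague convergence.

Replacing $n$ by $\lambda n$ shows that the limit is invariant under $(a,b)\mapsto(\lambda^2a,\lambda b)$. This gives the product form.
\end{proof}

\subsection{Skeletons}
Fix $\Lambda\ge4$. Call a pair of vertices $x,y$ {\bf admissible} at scale $n\ge1$ if
$$|x|,|y|\le\Lambda n\qquad\mbox{and}\qquad|x-y|\ge|y|+n/\Lambda.$$
Let $\mu^{xy}$ be the restriction of $\mu_N$ to the event $\{x\in A,\ y\notin A\}$. We write $\mu^{xy}(Y;E)$ for the integral of $Y$ over an event $E$. Until section \ref{end}, constants may depend on $\Lambda$, and $N$ is large compared with everything else.

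Color the tree of $0$ red and the other tree blue. Run Wilson's algorithm first from $x$ and then from $y$, producing branches $\eta^x$ and $\eta^y$. The branch $\eta^x$ has diameter at least $n/\Lambda$. So the walk from $y$ avoids it with probability $O(1/\log N)$, and $\mu^{xy}$ has total mass at most $C$.

Let $R=2^J\ge8\Lambda n$ and $Q=[-R,R]^2$. For $0\le k\le J$ put $r_k=2^{-k}R$ and $Z_k=Q\cap r_k\Z^2$. Continue the algorithm from the points of $Z_0$, then $Z_1$, and so on. The {\bf skeleton} $S_k$ is the forest present once $Z_k$ has been used, and $\cS_k$ is the $\sigma$-field it generates. Such nets were used in the same way by Schramm \cite{Sch}.

Once $\eta^x$ and $\eta^y$ are present, a walk within distance $t$ of the current forest hits it before moving $3t$ with probability at least $c$, for every $t\geq1$. Indeed, if $t\le10\Lambda n$ then both trees have diameter at least $ct$. If $t$ is larger and the red tree has diameter less than $t/10$, then $\eta^y$ passes within $t/5$ of each of its points. For $t\le n$ the estimate also holds for the walk from $y$.

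A {\bf $t$-approach} of a walk is a time at which it is in $Q$ and within $t$ of the current forest. After each one we wait until the walk has moved $3t$ before counting the next. Then
\begin{equation}\label{approach}
\Pr(\mbox{a given walk makes at least }j\ t\mbox{-approaches})\le Ce^{-cj}.
\end{equation}

For $k\ge1$ and $tr_k\le R/8$, let $B_k(t)$ be the event that for some $z\in Z_k$, the path from $z$ to $S_{k-1}$ meets $\frac34Q$ and has diameter greater than $tr_k$. Given $\cS_{k-1}$, this path is a loop-erased walk. Every point of $Q$ is within $r_{k-1}$ of $S_{k-1}$, so the walk must make at least $ct$ $r_{k-1}$-approaches. Hence
\begin{equation}\label{Bk}
\mu^{xy}(B_k(t))\le C4^ke^{-ct}.
\end{equation}
Put $B_k=B_k(k^2)$, which is $\cS_k$-measurable. Let $m$ be large. Following a branch down through the levels shows that, outside $\bigcup_{k>m}B_k$,
\begin{equation}\label{chain}
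\mbox{every vertex of $\textstyle\frac12Q$ is joined to $S_m$ by a path of diameter at most $C_1m^2r_m$.}
\end{equation}
Here $C_1$ is an absolute constant, and the constants in (\ref{approach}) and (\ref{Bk}) do not depend on $R$.

\begin{lemma}\label{tight}
For every $\eps>0$ there is $B$ such that $\mu^{xy}(\diam A>Bn)<\eps$ for all $n$ and all admissible pairs.
\end{lemma}

\begin{proof}
By (\ref{beurling}) applied to the walk from $y$, there is $B'$ such that the event $\{\diam\eta^x>B'n\}$ has mass less than $\eps/3$. Choose $m$ so that $\bigcup_{k>m}B_k$ has mass less than $\eps/3$ and $C_1m^22^{-m}<1/8$.

Now take $R/n$ very large. A walk from a point of $Z_m\setminus\{0\}$ can reach $\eta^x$ only by crossing many dyadic annuli, each of which is crossed by $\eta^y$. There are $O(4^m)$ such points. So outside a further mass $\eps/3$ they are all blue, and the red part of $S_m$ is $\eta^x$. By (\ref{chain}), $A\cap\frac12Q\subset\frac14Q$. Since $A$ is connected, $A\subset\frac14Q$.
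\end{proof}

\subsection{The characteristic function}
From now on $8\Lambda n\le R<16\Lambda n$. As is usual for local limit theorems in lattice models, we condition on enough of the configuration to leave a sum of independent variables. Each summand is controlled by the next lemma, which is proved in the appendix.

\begin{lemma}\label{window}
There are absolute constants $c,\rho_0>0$ with the following property. Let $U$ be a subset of an $\ell\times\ell$ square of vertices, with its outer boundary colored red and blue. In the uniform spanning forest of $U$ rooted at the boundary, let $X$ be the number of vertices attached to red roots, and let $h(v)$ be the probability that $v$ is one of them. Suppose that some $z\in U$ has $h(z)\in[\frac14,\frac34]$ and is at distance at least $\rho\ge\rho_0$ from the boundary. Then
$$|\E e^{i\xi X}|\le1-c\,\xi^2\rho^4\quad\mbox{if }|\xi|\ell^2\le1,\qquad\qquad
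|\E e^{i\xi X}|\le1-c\,\xi^2/\ell\quad\mbox{if }|\xi|\le\pi.$$
\end{lemma}

\begin{lemma}\label{fourier}
If $2^k\le\sqrt n$, $|\xi|\le\pi$ and $|\xi|n^2\ge4^k$, then
$$\int\left|\E\bigl(e^{i\xi|A|}\bigm|\cS_k\bigr)\right|d\mu^{xy}\le C(|\xi|n^2)^{-3}.$$
\end{lemma}

\begin{proof}
We may assume that $|\xi|n^2$, and hence $n$, is large. For a level $m$ put
$$r=r_m,\qquad\rho=r/m^8,\qquad\ell=C_2m^2r,$$
where $C_2$ is an integer with $C_2\ge2C_1+6$. We choose $m$ as follows.
\begin{itemize}
\item If $|\xi|\le n^{-1/4}$, take the least large $m$ with $|\xi|\ell^2\le1$. Then $|\xi|\ell^2\ge\frac14$ and $4^m\ge|\xi|n^2$.
\item If $|\xi|>n^{-1/4}$, take $m$ with $n^{1/10}\le r<2n^{1/10}$.
\end{itemize}
In both cases $m\ge k$, the numbers $m$ and $\rho$ are large, and $e^{-cm^2}\le C(|\xi|n^2)^{-3}$. So it is enough to bound the integral by $Ce^{-cm^2}$ with a $\sigma$-field containing $\cS_m$ in place of $\cS_k$.

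Let $\lambda$ be a large absolute constant. We discard three events:
\begin{enumerate}
\item[(a)] $B_j(m^2)$ occurs for some $j\le m$ with $2^j\ge8m^2$;
\item[(b)] $B_j$ occurs for some $j>m$;
\item[(c)] the walk from $y$, or from a point of $Z_m$, makes more than $m^2$ $2\lambda\rho$-approaches.
\end{enumerate}
By (\ref{approach}) and (\ref{Bk}) their mass is at most $Ce^{-cm^2}$. For the walk from $y$ we also use that, after its first $m^2$ approaches, it must still escape from $Q$ to the sink without hitting $\eta^x$. This has probability $O(1/\log N)$, which cancels the total mass of $\mu_N$.
\smallskip

{\it Step 1: the two colors are seldom close.} Call a point {\bf squeezed} if it is within $\lambda\rho$ of both colors of $S_m$. Consider a ball of radius $2r$ in $\frac12Q$. Outside (a), at most $Cm^4$ branches of each level $j$ with $2^j\ge8m^2$ meet the ball. The coarser levels have $Cm^4$ branches altogether. So at most $Cm^5$ branches of $S_m$ meet the ball.

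Near a squeezed point pass two branches of different colors. The walk which produced the later one came within $2\lambda\rho$ of the forest there. So outside (c), the squeezed points in the concentric ball of radius $\frac32r$ are covered by $Cm^7$ disks of radius $8\lambda\rho$. Since $m^7\rho=r/m$, these disks cannot cover a path of diameter $r$.
\smallskip

{\it Step 2: many undecided points.} Let $h(z)$ be the probability that a walk from $z$ hits the red part of $S_m$ before the blue part or the sink. By the maximum principle, the set $\{h\ge\frac12\}$ and its complement are connected. They are therefore separated by a simple dual cycle $\Gamma$, which surrounds $0$ and $x$ but not $y$. Thus $\Gamma$ crosses the annulus $|y|+1\le|z-y|\le|x-y|$, whose width is at least $cn$. It contains $M\ge cn/\ell$ arcs, each running from a point to distance $r$ from that point, whose distances from $y$ differ by at least $3\ell$.

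By Step 1, the $j$-th arc crosses an edge $z_jz_j'$ with $h(z_j)\ge\frac12>h(z_j')$ and $z_j$ not squeezed. Suppose that $z_j$ were within $\rho$ of $S_m$. Only one color occurs within $\lambda\rho$, so by (\ref{beurling}) both $h(z_j)$ and $h(z_j')$ would be close to $0$, or both close to $1$. This is impossible. Hence $z_j$ is at distance at least $\rho$ from $S_m$, and the gradient inequality gives $h(z_j)\in[0.5,0.6]$.

The existence of $M$ such points is an $\cS_m$-measurable event. When it occurs we choose them by a fixed rule.
\smallskip

{\it Step 3: independence.} Take squares of side $\ell$ centered at the points $z_j$. They are disjoint and lie in $\frac12Q$. Run Wilson's algorithm from all the boundary vertices of these squares, enlarging $S_m$ to a forest $S'$. Given $S'$, the parts of the forest inside the different squares and outside all of them are independent. So $|A|=X_0+X_1+\dots+X_M$ with conditionally independent terms, where for $j\ge1$ the variable $X_j$ is of the kind described in Lemma \ref{window}.

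Outside (b), by (\ref{chain}), $S'$ agrees with $S_m$ within distance $m^2r$ of each $z_j$. This agreement is an event determined by $S'$. A walk from $z_j$ travels that far without hitting $S_m$ with probability at most $Ce^{-cm^2}$. So when the forests agree, each $z_j$ satisfies the hypotheses of Lemma \ref{window}.

If $|\xi|\le n^{-1/4}$, the conditional characteristic function of $|A|$ then has modulus at most
$$\exp(-cM\xi^2\rho^4)\le\exp(-c\,2^m/m^{42}).$$
If $|\xi|>n^{-1/4}$, it has modulus at most
$$\exp(-cM\xi^2/\ell)\le\exp(-c\,n^{3/10}/m^4).$$
Both bounds are at most $Ce^{-cm^2}$.
\end{proof}

Let $2^k\le\sqrt n$, and let $Y$ be $\cS_k$-measurable with $|Y|\le1$. Apply Fourier inversion, using the trivial bound for $|\xi|n^2<4^k$ and Lemma \ref{fourier} for the other frequencies. This gives
\begin{eqnarray}
|\mu^{xy}(Y;|A|=s)|&\le&Cn^{-2}\bigl(4^k\mu^{xy}(|Y|)+16^{-k}\bigr),\label{sup}\\
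|\mu^{xy}(Y;|A|=s)-\mu^{xy}(Y;|A|=s')|&\le&C\,16^k\,|s-s'|\,n^{-4}.\label{lip}
\end{eqnarray}
Taking $k=0$, $Y=1$ and $s'=0$, we find
\begin{equation}\label{density}
\mu^{xy}(|A|=s)\le C\min(n^{-2},\ s\,n^{-4}).
\end{equation}

\begin{lemma}\label{cont}
Let $F$ be either the constant $1$ or a continuous function of compact support with values in $[0,1]$. Put $f^{xy}(s)=\mu^{xy}(F(\capa A/n);|A|=s)$. For each $\eps>0$ there is $\theta>0$ such that, for all large $n$ and all admissible pairs,
$$n^2|f^{xy}(s)-f^{xy}(s')|\le\eps\qquad\mbox{whenever }|s-s'|\le\theta n^2.$$
\end{lemma}

\begin{proof}
For $F=1$ this is (\ref{lip}). Otherwise increase $\Lambda$ until $F$ vanishes beyond $R/(16n)$. Let $Y_m$ be the value of $F$ when $A$ is replaced by the red part of $S_m$.

If this red part leaves $\frac14Q$, then $Y_m$ and $F(\capa A/n)$ both vanish. If it does not and (\ref{chain}) holds, then it is within Hausdorff distance $C_1m^2r_m$ of $A$. So outside $\bigcup_{k>m}B_k$ we have $|F(\capa A/n)-Y_m|\le\omega_m$, where $\omega_m\to0$.

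By (\ref{Bk}) and (\ref{sup}),
$$\sum_{k>m}\mu^{xy}(B_k,\ |A|=s)\le Cn^{-2}\sum_{k>m}\bigl(16^ke^{-ck^2}+16^{-k}\bigr)+Ce^{-c\log^2n}.$$
The last term accounts for the levels with $2^k>\sqrt n$. With (\ref{density}), this shows that $n^2f^{xy}(s)$ is within $\eps/3$ of $n^2\mu^{xy}(Y_m;|A|=s)$ for every $s$, provided that $m$ and then $n$ are large. Now apply (\ref{lip}) to $Y_m$.
\end{proof}

\subsection{Proof of Lemma \protect\ref{local}}\label{end}
Let $N\to\infty$ in the estimates above, so that they hold for $\mu$. With $F$ as in Lemma \ref{cont} and $n^2\le s\le2n^2$, put
$$w_F(s)=\sum_{A\ni0,\ |A|=s}\mu(A)F(\capa A/n).$$
Fix a small $\delta>0$. For $|x|\ge\delta n$ let $R_x=\max(|x|,n/\delta)$, and let $V_x$ be the set of vertices within distance $R_x/2$ of $-3R_xx/|x|$. For $y\in V_x$ we have $|x-y|\ge|y|+0.9|x|$.

A set $A$ of size $s$ occupies a fraction $O(\delta^2)$ of each $V_x$. For large $n$, a fraction $O(\delta^2)$ of its points lie within $\delta n$ of the origin. Hence
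\begin{equation}\label{split}
\sum_{|x|\ge\delta n}\frac1{|V_x|}\sum_{y\in V_x}f^{xy}(s)=(1+O(\delta^2))\,s\,w_F(s).
\end{equation}

If $|x|>n/\delta$, the pair $x,y$ is admissible at scale $|x|$ with $\Lambda=4$. By (\ref{density}) these terms contribute at most $C\sum_{|x|>n/\delta} s|x|^{-4}=O(\delta^2)$, with an absolute constant. There are $O(n^2/\delta^2)$ other values of $x$, and for them the pair is admissible at scale $n$ with $\Lambda=4/\delta$. We draw three conclusions.

First, fixing $\delta$ and using (\ref{density}) gives $s\,w_1(s)\le C$. In particular $\kappa$ is finite.

Second, letting $\delta$ be small and using Lemma \ref{cont}, we get
\begin{equation}\label{equi}
\lim_{\theta\to0}\ \limsup_{n\to\infty}\ \max_{|s-s'|\le\theta n^2}n^2|w_F(s)-w_F(s')|=0 ,
\end{equation}
where $s$ and $s'$ range over $[n^2,2n^2]$.

Third, (\ref{split}) also holds when $F$ is the indicator function of $[B,\infty)$. Summing over $s$ and using Lemma \ref{tight} gives
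\begin{equation}\label{tightb}
\lim_{B\to\infty}\ \limsup_{n\to\infty}\ \nu_n([1,2]\times[B,\infty))=0.
\end{equation}

Now take $n=\sqrt s$. By (\ref{equi}), $s\,w_F(s)$ differs from
$$\frac1\theta\int_{1\le a\le1+\theta}F(b)\,d\nu_n$$
by an amount which tends to zero as $n\to\infty$ and then $\theta\to0$. By Lemma \ref{scaling} and (\ref{tightb}), this expression tends to
$$\frac1\theta\int_1^{1+\theta}\frac{da}a\int F(\beta\sqrt a)\,\kappa(d\beta),$$
and this tends to $\int F\,d\kappa$ as $\theta\to0$. So the limit in Lemma \ref{local} holds for $F=1$ and for functions of compact support. It therefore holds for all bounded continuous $F$.

It remains to see that $\kappa\ne0$. Take $x=(n,0)$ and $y=(-3n,0)$. The mass of $\mu^{xy}$ is at least $g_N(0,x)-g_N(0,y)$, which tends to $\frac1{2\pi}\log3$ as $N$ and then $n$ tend to infinity. By Lemma \ref{tight} and (\ref{density}), at least half of this mass is carried by sets with $|A|\ge cn^2$ and $\diam A\le Cn$. So $\nu_n$ gives mass bounded below to a fixed compact subset of $(0,\infty)^2$.
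\hfill$\square$

\section{The case of slits}\label{slits}
Let $x_j=(j+\frac12,j+\frac12)$ for $j\in\Z$, and let $\sigma_n=\{x_0,\dots,x_{n-1}\}$. The use of reflection in the diagonal to compute on the double cover is taken from Kenyon and Wilson \cite{KW}.

\begin{prop}\label{slit}
We have $W(\sigma_1)=2$, and for $n\ge1$
$$\frac{W(\sigma_{n+1})}{W(\sigma_n)}=\frac{\Gamma(n+\frac12)^2}{\Gamma(n)\Gamma(n+1)}=1-\frac1{4n}+O(n^{-2}).$$
Moreover $W(\sigma_n)\sim c_0(\capa\sigma_n)^{-1/4}$.
\end{prop}

\begin{proof}
Identify a finitely supported function on the diagonal with $f(z)=\sum f(x_j)z^j$. On either side of the diagonal, the harmonic extension of the mode $z=e^{i\theta}$ decays by a factor $t$ per layer, where $(t+1/t)|\cos\frac\theta2|=2$. The Dirichlet-to-Neumann multiplier of each side is thus $2-2t|\cos\frac\theta2|=|1-z|$. So the infimum of the Dirichlet energy over finitely supported extensions of $f$ is
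$$\cE(f)=\frac1{2\pi}\int_0^{2\pi}2\,|1-e^{i\theta}|\,|f(e^{i\theta})|^2\,d\theta,$$
and each side contributes half.

To define $\Delta^-$, put the sign $-1$ on the edges which join a point $x_j$, $j<0$, to the lower side of the diagonal. Write $f=f_++f_-$, where $f_+$ is supported on $j\ge0$ and $f_-$ on $j<0$. The signed energy is
$$\textstyle\frac12\cE(f_++f_-)+\frac12\cE(f_+-f_-)=\cE(f_+)+\cE(f_-).$$

The inverse of $\lim G_D^-|_{\sigma_n}$ is the quadratic form obtained by minimizing this energy with the values on $\sigma_n$ fixed. We may take $f_-=0$. Then $\cE(f_+)=2\sum u_j^2$, where $\sum u_jz^j=(1-z)^{1/2}f_+(z)$. The coefficients $u_0,\dots,u_{n-1}$ are related to the fixed values by a triangular matrix with unit diagonal. The sum of the other $u_j^2$ can be made arbitrarily small, because $(1-z)^{1/2}$ is an outer function. Hence
$$\lim\det(G_D^-|_{\sigma_n})=2^{-n}.$$

The denominator of $W(\sigma_n)$ is the determinant of the covariance of $n-1$ successive differences along the diagonal. This is a Toeplitz matrix with symbol $|1-z|^2/(2|1-z|)=|1-z|/2$. So $W(\sigma_n)=2/T_{n-1}$, where $T_j$ is the $j\times j$ Toeplitz determinant with symbol $|1-z|$. The pure Fisher--Hartwig formula \cite{BW} gives
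$$T_j={\sf G}(3/2)^2\,\frac{{\sf G}(j+1){\sf G}(j+2)}{{\sf G}(j+\frac32)^2}\sim{\sf G}(3/2)^2j^{1/4}.$$
The ratio follows from ${\sf G}(t+1)=\Gamma(t){\sf G}(t)$, and the constant from $\capa\sigma_n\sim\sqrt2\,n/4$.
\end{proof}

\section{Sandpile waves}\label{sand}
In the abelian sandpile, a site holding at least four grains topples by sending one grain to each neighbor. Grains which leave the box are lost. Suppose that adding a grain makes the origin unstable. Topple the origin once, and then carry out all possible topplings at other sites. The set of sites which have toppled is the first {\bf wave}. If the origin is unstable again, repeat this to get the second wave, and so on.

Ivashkevich, Ktitarev and Priezzhev \cite{IKP} gave a bijection between pairs consisting of a recurrent configuration and one of its waves, and spanning forests with two trees rooted at $0$ and at the sink. The wave is the vertex set of the tree of $0$ (see also \cite{BHJ}). There are $\tau_N$ recurrent configurations, so the expected number of waves of size $s$ is $\mu_N(|A|=s)$. Hence
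$$w(s)=\sum_{A\ni0,\ |A|=s}\mu(A).$$
By Lemma \ref{local} with $F=1$, $s\,w(s)$ tends to the total mass of $\kappa$. This proves Theorem \ref{waves}.

\section{Open problems}
\begin{enumerate}
\item Let the vacancy make random slides, so that it performs a random walk on its tree. The walk dimension of the uniform spanning tree is $13/4$ \cite{BM}. Together with Theorem \ref{main}, this suggests a mean square displacement of order $t^{7/13}$. Can this be proved?

\item Can the constant $c_1$ be evaluated? This requires a joint moment of the area and the capacity of an SLE$_2$ loop.

\item Our local law is for a single vacancy. What is the size distribution of the accessible regions when there are finitely many vacancies, which can free one another?

\item Does Theorem \ref{main} hold for Temperley's construction on other periodic planar graphs? The exact computation in section \ref{slits} would have to be replaced.
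\end{enumerate}

\section{Appendix}
We prove Lemma \ref{window}. By Wilson's algorithm, $h$ is the harmonic function on $U$ with boundary values $1$ on red and $0$ on blue. Let $I_v$ be the indicator that $v$ is red.

\subsection{Low frequencies}
Sample the branch $\eta$ from $z$ first. Given $\eta$, the mean of $I_v$ is the harmonic function $h_\eta$ obtained by adding $\eta$ to the boundary, with the color of $z$. If $z$ is red then $h_\eta\ge h$. Therefore
$${\rm Cov}(I_z,I_v)=\E\bigl[I_z\,(h_\eta(v)-h(v))\bigr]\ge0\qquad\mbox{for all }v.$$

Let $\theta$ be a small absolute constant and $|v-z|\le\theta\rho$. The gradient inequality gives $h(v)\le0.8$. When $z$ is red, (\ref{beurling}) gives $h_\eta(v)\ge0.9$. So the covariance is at least $1/40$ for these $v$.

Summing over $v$ gives ${\rm Cov}(I_z,X)\ge c\rho^2$, and so ${\rm Var}\,X\ge c\rho^4$. Let $X'$ be an independent copy of $X$. If $|\xi|\ell^2\le1$ then $|\xi(X-X')|\le1$, and
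$$|\E e^{i\xi X}|^2=\E\cos\xi(X-X')\le1-c\,\xi^2\,{\rm Var}\,X .$$
This proves the first bound.

\subsection{High frequencies}
Along a straight path from $z$ to the boundary, $h$ changes by at least $1/4$. So there is an edge at some $v\in U$ across which $h$ changes by at least $1/(4\ell)$.

Delete $v$ and its four edges. Let $h'$ be the harmonic function on the remaining graph with the same boundary values, and let $\omega$ be its oscillation on the four neighbors of $v$. Write $\cE$ and $\cE'$ for the Dirichlet energies before and after the deletion. Extending $h'$ to $v$ by its value at one neighbor, and using the Dirichlet principle twice, we have
$$\cE'(h')+\frac1{16\ell^2}\le\cE(h)\le\cE'(h')+3\omega^2 .$$
Thus $\omega\ge c/\ell$. In the uniform forest of the smaller graph, the neighbors of $v$ therefore include both colors with probability at least $c/\ell$.

The vertex $v$ is a leaf with probability at least $6^{-3}$. To see this, delete three of its edges in turn. At each stage, going around the eight vertices surrounding $v$ shows that the edge has effective resistance at most $5/6$.

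Given that $v$ is a leaf, the rest of the forest is uniform on the smaller graph, and $v$ is attached to an independent uniformly chosen neighbor. So with probability at least $c/\ell$, the variable $X$ is conditionally a constant plus a Bernoulli variable with parameter in $[\frac14,\frac34]$. The characteristic function of such a variable has modulus at most $1-c\xi^2$ for $|\xi|\le\pi$. This proves the second bound.
\hfill$\square$

\end{document}
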